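# The Sobolev Threshold and Non-uniqueness above Scaling for the Non-cutoff Boltzmann Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small perturbations of a Maxwellian in $L^2_vH^m_x$ generate a unique global solution of the three-dimensional non-cutoff Boltzmann equation with hard potential when $m>3/2$. We prove that this threshold is sharp: for every $0<m\le 3/2$ there are arbitrarily small data with no solution in this space on any time interval. We then show that scaling does not govern uniqueness either. For $0<\gamma+2s\le2$ we construct data lying above the Maxwellian, arbitrarily close to it in $H^m\cap L^p$ with $m<\frac{3s}{1+2s}$ and $p<2+6s$, which have a continuum of solutions. On the torus these solutions are global. If one vacuum point is allowed, the Sobolev range becomes $m<2s$, $m\le 3/2$, and all velocity moments stay bounded. In particular, for the potential $r^{-k}$, small-data uniqueness fails in the critical space $L^3$ if $2<k<6$, and in the critical space $H^{1/2}$ if $2<k<4$.

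**Contents.** 1. Introduction. 2. Loss of spatial regularity. 3. Estimates on the collision operator. 4. Chain of beams. 5. Non-uniqueness for hard potential. 6. Appendix.

## 1. Introduction

The theory of the non-cutoff Boltzmann equation near equilibrium has been developed in spaces of steadily decreasing regularity. Deng [11] proved global well-posedness on the whole space in $L^2_vH^m_x$, $m>3/2$, and pointed to the open problem of finding the optimal space of data with a unique global solution. Scaling suggests that half a derivative in $x$ should suffice, and for hard spheres any $m>1$ does [10]. We show that neither statement carries over to long-range interactions.

### 1.1. Equation

For $x,v\in\mathbb R^3$ we study
$$\mathcal TF:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad Q(G,F)=\int_{\mathbb R^3}\int_{\mathbb S^2}B\,(G'_*F'-G_*F)\,d\sigma dv_*. \tag{1.1}$$
Primes and stars denote evaluation at $v_*$ and at
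$$v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .$$
We write $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+\mu^{1/2}f$.

### 1.2. Collision kernel

Let $\theta$ be the angle between $v-v_*$ and $\sigma$. We take $B=|v-v_*|^\gamma b(\cos\theta)$, symmetrized so as to be supported in $\theta\le\pi/2$. We assume
$$b(\cos\theta)\approx\theta^{-2-2s},\qquad \theta^{2+2s}b(\cos\theta)=b_0+O(\theta^{\delta_0}), \tag{1.2}$$
with $0<s<1$ and $0<\delta_0\le1$. As in [11], hard potential means $\gamma+2s\ge0$.

The potential $r^{-k}$ has $s=1/k$ and $\gamma=1-4/k$, so $\gamma+2s>0$ exactly when $k>2$. It satisfies (1.2), because its deflection angle is a smooth function, with a simple zero, of the $(-k)$-th power of the impact parameter; see also [18].

### 1.3. Preliminary result

We call $F$ a *weak solution* on $[0,T]$ with datum $F_0$ if, for all $\varphi\in C_c^\infty([0,T)\times\mathbb R^6)$,
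$$\int F\,\mathcal T\varphi+\int F_0\varphi|_{t=0}+\int FF_*\,\mathcal A\varphi=0,\qquad \mathcal A\varphi=\lim_{\theta_0\to0}\int_{\theta>\theta_0}B(\varphi'-\varphi)\,d\sigma, \tag{1.3}$$
and the integrals converge absolutely. Since $|\mathcal A\varphi|\lesssim|v-v_*|^{\gamma+1}+|v-v_*|^{\gamma+2}$, they do so whenever $f\in L^\infty_tL^2_{x,v}$.

The positive result is [11, Theorem 1.3]. For data supported in $|x|\le1$ it says the following. If $\gamma+2s\ge0$, $m>3/2$ and $\|f_0\|_{L^2_vH^m_x}$ is small, there is a global solution $f\in L^\infty_tL^2_vH^m_x$, unique among solutions with small energy and dissipation. By comparison, the symmetry $F\mapsto cF(ct,cx,v)$ preserves the norms of $L^2_v\dot H^{1/2}_x$ and $L^3_{x,v}$.

Write $v=(v_1,v_\perp)$. Two coefficients describe the diffusion in $v_1$ generated by a density $G$:
$$\mathfrak a[G](v)=c_*\int G(u)|v-u|^\gamma|(v-u)_\perp|^{2s}du,\qquad \nu[G](v)=\int|G(u)||v-u|^{\gamma+2s}du,$$
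where $c_*=2^{-2s}b_0\int_{\mathbb R^2}(1-\cos z_1)|z|^{-2-2s}dz$.

### 1.4. Main result

Our first theorem shows that, among $m>0$, the result of [11] holds exactly when $m>3/2$.

**Theorem 1.1.** *Assume $\gamma+2s\ge0$ and let $\varepsilon_0>0$.*

*(1) For every $0<m\le3/2$ there is $f_0\ge0$, supported in $|x|\le1$, with $\|f_0\|_{L^2_vH^m_x}\le\varepsilon_0$, which has no weak solution $f\in L^\infty(0,T;L^2_vH^m_x)$ for any $T>0$.*

*(2) There is $f_0\in\bigcap_{r>0}L^2_vH^r_x$, supported in $|x|\le1$, with $F_0\ge0$ and $\|f_0\|_{L^2_vH^{3/2}_x}\le\varepsilon_0$, which has no weak solution $f\in L^\infty(0,T;L^2_vH^m_x)$ for any $T>0$ and any $m>0$.*

One could still hope for a unique solution that leaves the space of its datum. Our main theorem rules this out in a range extending above the critical regularity.

**Theorem 1.2.** *Assume $0<\gamma+2s\le2$. Let $m\ge0$ and $2\le p<\infty$ satisfy one of the conditions*
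$$\text{(A)}\quad m<\frac{3s}{1+2s},\ \ p<2+6s;\qquad\qquad\text{(B)}\quad m<2s,\ \ m\le\frac32,\ \ (1-2s)p<2 .$$
*For every $\varepsilon_0>0$ there is a datum $F_0\ge0$, smooth for $x\ne0$ and equal to $\mu$ for $|x|\ge1$, with*
$$\|f_0\|_{H^m_{x,v}}+\|f_0\|_{L^p_{x,v}}\le\varepsilon_0,$$
*which has nonnegative weak solutions $F^\lambda$, $\lambda\in[0,1]$, on some interval $[0,T]$. No two of them agree on any interval $(0,t)$. Moreover:*

*(1) $f^\lambda$ is weakly continuous in $L^2_{x,v}$, strongly continuous at $t=0$, and $F^\lambda-\mu\in L^\infty_tL^p_{x,v}$.*

*(2) $F^\lambda\le Ct^{-C}e^{-|v|^2/4}$. Mass, momentum and energy are locally conserved, and*
$$\mathscr H(F^\lambda(t))+\int_0^t\mathscr D(F^\lambda)\,dt'\le\mathscr H(F_0),$$
*where $\mathscr H$ is the entropy relative to $\mu$ and $\mathscr D$ is the entropy dissipation.*

*(3) In case (A), $F_0\ge\mu$, $\int F^\lambda dv\ge\frac12$ and $\int F^\lambda e^{|v|^2/4}dv\le Ct^{-1/8}$. In case (B), $\int F^\lambda e^{|v|^2/4}dv\le C$.*

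**Corollary 1.3.** *Case (A) also holds for $x\in\mathbb T^3$. There the solutions $F^\lambda$ extend to global solutions which are smooth for $t>T$.*

**Remark 1.4.** For the potential $r^{-k}$, $k>2$, condition (A) reads $m<3/(k+2)$ and $p<2+6/k$. These kernels have $s<1/2$, and they include Maxwell molecules. If $s>3/4$, condition (B) covers every $0\le m\le3/2$. For cutoff Maxwell molecules, by contrast, the bounds in (3) imply uniqueness by Gronwall's inequality in $L^1$. We do not know whether the exponents in (A) and (B) are optimal for uniqueness, and we do not prove that $F^\lambda$ is smooth on $(0,T)$.

Global solutions near equilibrium were constructed in Sobolev spaces in [3, 16], in $B^{3/2}_{2,1}$ in [19], and in the Wiener algebra in [14]. Data without spatial regularity are treated in [4, 7, 22], and uniqueness of large solutions under additional hypotheses in [12, 17]. All the existence results just listed use norms that control a supremum in $x$. With angular cutoff, uniform continuity of the solution map fails for $m<1$ [8, 9, 10], which concerns two nearby data rather than a single one.

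The work closest to Theorem 1.2 is the non-uniqueness theorem for hard spheres in [20]. Its datum has finite mass, energy and entropy, and its density is of the order of the inverse length scale. Interleaved cold beams, labelled components and a vanishing seed appear there as they do here.

Our mechanism is specific to grazing collisions. A grating of period $th$ in $x_1$ is blurred at time $t$ by deflections of size $h$, and producing these costs an integrated density of only $h^{2s}$. Two beams with complementary gratings cross without colliding. If a few particles of the first lie in its gaps, they blur a second grating carried by the other beam, and the effect is amplified along an infinite chain accumulating at $t=0$. The factor $h^{2s}$ is what beats the scaling. The main difficulty is that the beams have unbounded amplitude and stay in the gas after use. We control them by a barrier built on the stable density.

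Starting an unstable mode from an infinitely small scale goes back to [23, 1]. Gluing countably many pieces, as in Theorem 1.1, follows [6]. Barrier arguments for the Boltzmann equation come from [15, 21].

### 1.5. Organization of the article

Section 2 proves Theorem 1.1 and is independent of Sections 3–5. Section 3 contains three estimates on $Q$. In Section 4 we construct the beams and prove uniform bounds for a cutoff approximation. Section 5 proves Theorem 1.2 and its corollary. Standard tools are collected in the Appendix.

### 1.6. Notations

We write $\langle v\rangle=(1+|v|^2)^{1/2}$, and $|\partial|^{2s}$ is the fractional Laplacian in one variable. The mean of a periodic function $g$ is $\overline g$. We fix an even $\chi\in C_c^\infty((-1,1))$ which equals $1$ on $[-\frac12,\frac12]$ and is nonincreasing on $[0,\infty)$. The symbols $\lesssim$ and $\approx$ denote inequalities up to constants.

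## 2. Loss of spatial regularity

### 2.1. The frozen equation

Oscillations of frequency $\omega$ in $v$ decay in a time $\omega^{-2s}$, during which transport is negligible.

**Lemma 2.1.** *Let $U$ be a ball, $\psi\in C_c^\infty(U)$, $m>0$, and $\mu^{-1/2}G_k\in L^2(U\times\mathbb R^3)$ for $|k|<n$. Suppose that, along a sequence $\omega\to\infty$, there are weak solutions $F^\omega$ on $[0,T]$ whose data equal $\sum_kG_ke^{ik\omega v_1}$ for $x\in U$, with $\|f^\omega\|_{L^\infty_tL^2_vH^m_x}\le M$. Then for all $t>0$,*
$$\sum_k\big\|\psi\mu^{-1/2}e^{-t|k|^{2s}\mathfrak a[G_0]}G_k\big\|^2_{L^2_vH^m_x}\le C_{\psi,m}(1+M)^2. \tag{2.1}$$

*Proof.* 1. Let $r=|v-v_*|$. We have $v'-v=-\sin^2(\theta/2)(v-v_*)+\frac r2\sin\theta\,\mathbf e$, where $\mathbf e\perp v-v_*$ is a unit vector. Let $\varphi=\varphi_0(v)e^{-ik\omega v_1}$ with $\varphi_0\in C_c^\infty$. The mean of $\varphi'-\varphi$ over $\mathbf e$ is $O(\min\{1,\omega^2\theta^2(r+r^2)\})$. Dominated convergence in the variable $\omega\theta$ gives
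$$\omega^{-2s}e^{ik\omega v_1}\mathcal A\varphi\longrightarrow-c_*|k|^{2s}r^\gamma|(v-v_*)_\perp|^{2s}\varphi_0(v), \tag{2.2}$$
with the majorant $Cr^\gamma(r+r^2)^s$. Since $\gamma+s>-1$, the convergence holds in $L^2(\mu\mu_*dvdv_*)$.

2. Put $\widetilde F^\omega(t)=F^\omega(\omega^{-2s}t)$. By (1.3) with a fixed test function, $\widetilde F^\omega(t)\rightharpoonup G_0$ on $U\times\mathbb R^3$ for almost every $t$. The operator $\mathfrak a:L^2(\mu^{-1})\to L^2(\mu)$ is Hilbert–Schmidt, and $H^m(U)\subset L^2(U)$ is compact. Hence $\mathfrak a[\widetilde F^\omega(t)]\to\mathfrak a[G_0]$ strongly in $L^2(U;L^2(\mu))$, boundedly in $t$.

3. Along a subsequence, $\widetilde F^\omega e^{-ik\omega v_1}\rightharpoonup g_k$ in $L^2_{\rm loc}([0,\infty);L^2(U;L^2(\mu^{-1})))$. Test the rescaled equation with $\varphi_1(t,x)\varphi_0(v)e^{-ik\omega v_1}$. The transport term is $O(\omega^{-2s})$. Step 2 and (2.2) therefore give
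$$\partial_tg_k=-|k|^{2s}\mathfrak a[G_0]g_k,\qquad g_k(0)=G_k .$$
The modulations $e^{ik\omega v_1}$ are isometries of $L^2(t',t'';L^2_vH^m_x)$, and they are asymptotically orthogonal by the Riemann–Lebesgue lemma. Bessel's inequality yields (2.1) averaged over any interval $(t',t'')$. Lower semicontinuity gives it for every $t$. ∎

Fix a nonzero $0\le\zeta\in C_c^\infty(\mathbb R^3_v)$. Choose $c_0>0$ such that $16c_0\le\mathfrak a[\zeta]\le1/c_0$ on $\operatorname{supp}\zeta$. The normalized Fejér kernel
$$\Pi_n(y)=n^{-1/2}\sum_{|k|<n}(1-|k|/n)e^{iky}$$
is nonnegative, has mean $n^{-1/2}$, and has mean square at most $2$.

**Lemma 2.2.** *Given $U,\psi,m,M,T$, there is $M'$ with the following property. Let $\iota\in\{0,1\}$ and $\delta>0$, with $\delta=1$ if $\iota=1$. Let $\Phi,\rho\ge0$ be smooth functions of $x$, supported in $\{\psi=1\}$, such that*
$$\|\Phi e^{-c\rho}\|_{H^m}\ge M'\qquad\text{for all }c\in[c_0,1/c_0]. \tag{2.3}$$
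*Then there are $n,\omega\ge1$ such that no weak solution on $[0,T]$ whose datum equals*
$$\iota\mu+\zeta(v)\big(\delta\rho(x)+\Phi(x)\Pi_n(\omega v_1)\big) \tag{2.4}$$
*on $U$ satisfies $\|f\|_{L^\infty_tL^2_vH^m_x}\le M$.*

*Proof.* Otherwise (2.1) holds for every $n$, with $G_0=\iota\mu+\zeta(\delta\rho+n^{-1/2}\Phi)$. Take $t=n^{-2s}/\delta$ and $n/4\le k\le n/2$. Then
$$e^{-tk^{2s}\mathfrak a[G_0]}G_k=n^{-1/2}\Big(1-\frac kn\Big)\zeta\,e^{-\iota(k/n)^{2s}\mathfrak a[\mu]}\cdot\Phi\,e^{-c(\rho+\delta^{-1}n^{-1/2}\Phi)},$$
where $c=(k/n)^{2s}\mathfrak a[\zeta](v)\in[c_0,1/c_0]$ on $\operatorname{supp}\zeta$. For large $n$, the factor depending on $x$ has $H^m$ norm at least $M'/2$. The left side of (2.1) is then at least $c_\zeta M'^2$, which is impossible for large $M'$. ∎

### 2.2. Proof of Theorem 1.1

After division by $\mu^{1/2}$, the second term of (2.4) has $L^2_vH^r_x$ norm at most $C_\zeta(\delta\|\rho\|_{H^r}+\|\Phi\|_{H^r})$, whatever $n$ and $\omega$ are. We place one such term in each of a sequence of disjoint balls $U_j\subset\{|x|<1\}$, $j\ge1$. In $U_j$ we use Lemma 2.2 with $M=j$, $T=1/j$, and $\psi=1$ on a smaller ball. Let $\varepsilon_j=c\,2^{-j}\varepsilon_0$ with $c$ small.

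1. For (1), take $\iota=1$. By Lemma 6.3, for any $A$ there is $\Phi\ge0$ with $\|\Phi\|_{H^{3/2}}\le\varepsilon_j$ and $\Phi=A$ on some ball. In that ball choose a rapidly oscillating $\rho\ge0$ with $\|\rho\|_{H^m}=\varepsilon_j$ and $\|\rho\|_\infty$ very small. The product estimate $\|\rho^l\|_{H^m}\le C^l\|\rho\|_\infty^{l-1}\|\rho\|_{H^m}$ gives
$$\|\Phi e^{-c\rho}\|_{H^m}=\|\Phi+A(e^{-c\rho}-1)\|_{H^m}\ge(Ac_0/2-1)\varepsilon_j .$$
So (2.3) holds for large $A$. Let $F_0$ be $\mu$ plus the sum of these terms. Any solution has norm greater than $j$ on $(0,1/j)$ for all large $j$, which proves (1).

2. For (2), take $\psi_0$ from Lemma 6.3 with small $H^{3/2}$ norm, and put the balls in $\{\psi_0=1\}$. Take $\iota=0$, and $m=1/j$ in $U_j$. Fix $\Phi\ne0$ with $\|\Phi\|_{H^{j+1}}\le\varepsilon_j$, and let $\rho=1+\cos(lx_1)$ on $\operatorname{supp}\Phi$. Pairing with $\Phi e^{ilx_1}$ shows that $\|\Phi e^{-c\rho}\|_{H^{1/j}}\gtrsim l^{1/j}$ for large $l$, uniformly in $c\in[c_0,1/c_0]$. So (2.3) holds for some $l$.

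Now choose $\delta$ with $\delta\|\rho\|_{H^{j+1}}\le\varepsilon_j$. Let $F_0$ be $(1-\psi_0)\mu$ plus the sum of these terms. Since $H^m\subset H^{1/j}$ with norm one for large $j$, we conclude as before. ∎

## 3. Estimates on the collision operator

From now on $0<\gamma+2s\le2$. Until the final passage to the limit, $Q$ has the truncated kernel
$$B\,\mathbf 1_{\theta\ge\theta_0}\,\chi(\theta_0|v-v_*|),$$
and all constants are independent of $\theta_0\in(0,1)$. We use the decomposition $Q(G,g)=\mathcal L_Gg+(S*G)g$ and the notation of Section 6.1.

### 3.1. Pointwise estimates

For $\vartheta\in[5/16,3/8]$ define
$$\|G\|_*=\int_{\mathbb R}\sup_{u_\perp}\big(|G(u)|\langle u\rangle^8e^{\vartheta|u|^2}\big)du_1 .$$
Let $r=|v-u|$. Since $\gamma>-2$, integration in $u_\perp$ gives
$$\int|G|e^{\vartheta|u|^2}(r^\gamma+r^{\gamma+2s})\,du\lesssim\langle v\rangle^2\|G\|_*,\qquad\int|G|e^{\vartheta|u|^2}\frac{r^{\gamma+2s+1}}{|(v-u)_\perp|}du\lesssim\langle v\rangle^3\|G\|_*. \tag{3.1}$$

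**Lemma 3.1.** *Let $P>0$ satisfy $P(\tilde v)\lesssim P(v)(\langle v\rangle/\langle\tilde v\rangle+\langle\tilde v\rangle/\langle v\rangle)^k$ for some $k$. If $|\nabla^i(e^{\vartheta|v|^2}g)|\lesssim P$ for $i\le2$, then*
$$|Q(G,g)|\lesssim\|G\|_*\langle v\rangle^2Pe^{-\vartheta|v|^2}.$$

*Proof.* Let $\tilde g=e^{\vartheta|v|^2}g$. By conservation of energy,
$$g(v+z)=e^{-\vartheta|v|^2}e^{\vartheta|u|^2}\Psi(z),\qquad\Psi(z)=\tilde g(v+z)e^{-\vartheta|u+z|^2}.$$
By (6.3), $P(v+z)\lesssim P(v)\langle u+z\rangle^k$ for $z\perp v-u$, $|z|\le r$. Hence
$$|\Psi(z)+\Psi(-z)-2\Psi(0)|\lesssim P(v)\min\{1,|z|^2\}.$$
Now apply (6.1) and (3.1). ∎

Let $\phi$ be the stable density of Section 6.3.

**Lemma 3.2.** *Fix an integer $q\ge8$ and $k\ge0$. Let $w$ be small, $w^{q/4}\le L$, $L^s\le w^4$ and $\theta_0\le L^2$. For $c\in\mathbb R$ and $|u_0|\le2$ put*
$$g(v)=\phi(y)\,\chi^q\Big(\frac{|v-u_0|}{4w}\Big),\qquad y=\frac{v_1-c}L,\qquad\mathcal R=Lw^{-12}\|G\|_*\langle v\rangle^{-k}e^{-\vartheta|v|^2}.$$
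*Then, with $o(1)\to0$ as $w\to0$,*
$$|Q(G,g)|\lesssim\big(L^{-2s}\nu[G]+\|G\|_*\big)g+\mathcal R, \tag{3.2}$$
$$\Big|Q(G,g)+L^{-2s}\mathfrak a[G]\frac{|\partial|^{2s}\phi(y)}{\phi(y)}g\Big|\lesssim o(1)L^{-2s}\|G\|_*g+\mathcal R. \tag{3.3}$$

*Proof.* The term $(S*G)g$ is $O(\|G\|_*g)$. We split $\mathcal L_Gg$ at $|z|=w^3$.

1. The loss from $|z|>w^3$ is $O(w^{-6}\nu[G]g)$, and $w^{-6}\le wL^{-2s}$. For the gain we use $|z|^{-2-2s}\le w^{-12}$ and
$$\int_{z\perp v-u}g(v+z)\,dz\lesssim\frac{Lr}{|(v-u)_\perp|}.$$
On its support $v'$ is bounded. Conservation of energy and (6.3) then give $e^{-\vartheta|u|^2}\lesssim\langle v\rangle^{-k-3}e^{-\vartheta|v|^2}$. By (3.1), the gain is $O(\mathcal R)$.

2. Small jumps matter only for bounded $v$, where $\nu[G]\lesssim\|G\|_*$. Write $g=\phi_0\chi_0^q$. If $\chi_0(v)<w$, then $|\nabla^2g|\lesssim L^{-2}w^{q-2}\le L$ on $B(v,w^3)$. So the small jumps, and the term with $\mathfrak a[G]$, are $O(\mathcal R)$.

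If $\chi_0(v)\ge w$, write $\chi_0^q(v+z)=\chi_0^q(v)(1+\epsilon(z))$. Then
$$|\epsilon(z)|\lesssim|z|w^{-2}\le w,\qquad|\epsilon(z)+\epsilon(-z)|\lesssim|z|^2w^{-4}.$$
With $\Delta_z=\phi_0(v+z)-\phi_0(v)$ we have
$$g(v+z)-g(v)=\chi_0^q(v)\big(\Delta_z+\Delta_z\epsilon(z)+\phi_0(v)\epsilon(z)\big).$$
Symmetrize in $z$, take absolute values and integrate against $|z|^{-2-2s}dz$, using (6.4) and (6.6). The first term gives $O(L^{-2s}g)$. The second gives $O(L^{1-2s}w^{-2}g)$ from $|z|\le L$ and $O(wL^{-2s}g)$ from $|z|>L$. The third gives $O(w^{-4}g)$. This proves (3.2), and shows that the last two terms are $O(wL^{-2s}g)$.

3. The velocities with $r\notin[w,1/w]$ contribute $o(1)\|G\|_*$ to $\nu[G]$, so they may be discarded in (3.3). For the others, (6.2) holds with relative error $o(1)$ when $Lw\le|z|\le w^3$. The jumps $|z|<Lw$ contribute $O(w^{2-2s}L^{-2s}\nu[G]g)$.

It remains to extend the integral of $\chi_0^q(v)\Delta_z$ against the homogeneous kernel to $|z|>w^3$. Its negative part is $O(w^{-6}\nu[G]g)$. By (6.4), its positive part is at most
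$$C\nu[G]\big(w^{-6}g+L\,w^{-9}\big)$$
as far as the jumps with $|z_1|\le L$ or $|z_1|\ge w^3$ are concerned. For the remaining jumps we integrate first along the line $z_1=\text{const}$ in the plane $z\perp v-u$. This bounds the inner integral by $Cw^{-9}Lr/|(v-u)_\perp|$, so they contribute $O(\mathcal R)$ by (3.1). Formula (6.4) now gives (3.3). ∎

### 3.2. Estimates in $L^1$

**Lemma 3.3.** *(1) If $\operatorname{supp}g+B(0,h)\subset\Omega$ and $|g|+h^2|\nabla^2g|\le1$, then*
$$\|\mathcal L_Gg\|_{L^1}\le C_B\,h^{-2s}|\Omega|\sup_\Omega\nu[G], \tag{3.4}$$
*where $C_B$ depends only on the kernel.*

*(2) Let $g(v)=\Psi(v,\xi(v))$ with $\xi(v)=c\pm v_1/h$. Assume:*

- *$\Psi$ is periodic in $\xi$, and $|\partial_v^a\partial_\xi^l\Psi|\lesssim(\varepsilon/h)^{|a|}$ for $|a|+l\le3$;*
- *$\Omega$ contains the $\varepsilon^{-1/4}h$-neighbourhood of the $v$-support of $\Psi$;*
- *$\Omega$ and $\operatorname{supp}G$ lie within $O(\varepsilon)$ of two points of $\{v_1=0\}$ at distance $2$;*
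- *$\varepsilon$ is small, $\theta_0\le h^2$ and $(h/\varepsilon)^{\delta_0}+h^{2-2s}\lesssim\varepsilon$.*

*Then*
$$\Big\|\mathcal L_Gg+2^{\gamma+2s}c_*h^{-2s}\Big(\int G\Big)(|\partial_\xi|^{2s}\Psi)(v,\xi(v))\Big\|_{L^1}\lesssim\varepsilon^{s/2}h^{-2s}|\Omega|\,\|G\|_{L^1}. \tag{3.5}$$

*Proof.* 1. The jumps $|z|\le h$ are estimated by Taylor's formula, and the loss from $|z|>h$ directly by (6.1). By the pre-post collisional change of variables, the $L^1$ norm of the remaining gain is at most
$$\iint|g||G_*|\int_{|v'-v|>h}B\,d\sigma\,dv_*dv\lesssim h^{-2s}\int|g|\,\nu[G]\,dv .$$

2. Split at $|z|=\varepsilon^{-1/4}h$. As in step 1, the large jumps are bounded by the right side of (3.5). So are the large jumps in the representation (6.4) of the main term.

For the small jumps, the function $z\mapsto\Psi(v+z,\xi(v+z))-\Psi(v,\xi(v+z))$ has second derivatives $O(\varepsilon^{3/4}h^{-2})$. Freezing the first argument therefore costs a factor $\varepsilon^{1/4+s/2}h^{-2s}$. Replacing the kernel by its homogeneous part (6.2) costs $\varepsilon h^{-2s}$. Finally, apply (6.4) and use $r^\gamma|(v-u)_\perp|^{2s}=2^{\gamma+2s}+O(\varepsilon)$. ∎

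## 4. Chain of beams

### 4.1. Scales and geometry

Let $N\ge0$ be an even integer and $K=(N+1)/(2s)$. For a small $\delta>0$ define the following powers of $\tau\in(0,1)$:
$$\eta=\tau^\delta,\quad\varepsilon=\eta^{2/s},\quad w=\varepsilon^{16/\min\{1,\gamma+2s\}},\quad h=\tau^K\eta^{-1/s},\quad\ell=h/\varepsilon,\quad D=\varepsilon^2\tau. \tag{4.1}$$
Thus $\tau^{N+1}=\eta^2h^{2s}$. Write $\ell=\tau^{K(1-\delta_1)}$ and $(\eta\varepsilon w)^2=\tau^{\delta_2}$, where $\delta_1,\delta_2$ are fixed multiples of $\delta$. We take $\delta$ so small that
$$8\delta_1\le\min\{1,\gamma+2s\},\qquad\delta_2\le\tfrac1{100},\qquad\ell^s\le w^5,\qquad\max\{\ell^{\delta_0},\ell^{2-2s}\}\le\varepsilon. \tag{4.2}$$
Next choose $\Lambda\ge4$ with $\Lambda^\delta\ge2C_0$, where $C_0$ is the constant in (5.4). That constant does not depend on $\Lambda$. Put $t_j=\Lambda^{-j}$, and let $\eta_j,\varepsilon_j,\dots$ be the values of (4.1) at $\tau=t_j$.

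We work with $0\le t\le T$ and $j\ge J$, where $T$ is small and $2t_{J-1}\le T$. Implicit constants may depend on $N,\delta,\Lambda$ and on the fixed profiles, but not on $T,J,j$ or on the parameters $n,\lambda$ below. In particular, scales with neighbouring indices are comparable. The symbol $o(1)$ refers to $T\to0$.

Identify the plane of the $\perp$ variables with $\mathbb C$, and set
$$\mathbf n_j=i^j,\qquad u_j=\mathbf n_j+\mathbf n_{j+1},\qquad X_j(t)=tu_j-2\sum_{l\ge j}t_{l+1}\mathbf n_l .$$
With $\tau_j=t+t_j$, the $j$-th beam will live essentially in
$$\mathcal S_j(t)=\{|x-X_j(t)|\le4D(\tau_j),\ |v-u_j|\le4w(\tau_j)\}.$$
On this set $t+|x|\approx\tau_j$.

We have $X_j-X_{j+1}=2(t-t_{j+1})\mathbf n_j$. For $k\ge j+2$, in the basis $(\mathbf n_j,\mathbf n_{j+1})$,
$$\tfrac12(X_j-X_k)=t\,\mathbf e-(a\,t_{j+1},a't_{j+2}),\qquad\mathbf e\in\{0,1\}^2,\quad a,a'\in[\tfrac34,1],$$
and $\mathbf e=0$ exactly when $k\equiv j\pmod4$. The last vector is at distance $\gtrsim t_j$ from the axes and the diagonal. Hence $|X_j-X_k|\gtrsim t_j$, and $|X_j-X_k|\gtrsim\tau_j$ if $k\not\equiv j$. Put $I_{j+1}=\{|t-t_{j+1}|\le16D_j\}$. We have shown:

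**(G)** *If the $x$-projections of $\mathcal S_j(t)$ and $\mathcal S_k(t)$ meet and $k\ne j$, then $\tau_k\approx\tau_j$ and one of the following holds: $k=j+1$ and $t\in I_{j+1}$; $k=j-1$ and $t\in I_j$; $k\equiv j\pmod 4$ and $t>t_j$.*

### 4.2. Approximate solution

Define
$$\xi_j=\frac{x_1+(t_j-t)v_1}{(t_j-t_{j+1})h_j},\quad y_j=\frac{(x_\perp-X_j(t))\cdot\mathbf n_j}{D_j},\quad\chi_j=\chi(y_j)\chi(\varepsilon_j\xi_j),\quad\zeta_j=\chi\Big(\frac{|v_\perp-u_j|}{w_j}\Big).$$
Then $\mathcal T\xi_j=0$ and $v_1=h_j\xi_j-\Lambda^{-1}h_{j+1}\xi_{j+1}$. For $t\in I_j$,
$$\partial_{v_1}\xi_{j-1}=\frac{1+O(\varepsilon_j^2)}{h_{j-1}},\qquad\partial_{v_1}\xi_j=O\Big(\frac{\varepsilon_j}{\ell_j}\Big),\qquad\partial_{v_1}\xi_{j+1}=-\frac{\Lambda+O(\varepsilon_j^2)}{h_{j+1}}. \tag{4.3}$$
So for $t\in I_j$ and $|v_1|\lesssim\ell_j$, the phase $\xi_j$ is a function of $x$ up to an error $O(\varepsilon_j)$.

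Fix smooth nonzero $2\pi$-periodic functions $\alpha,\beta:\mathbb R\to[0,1]$ with disjoint supports. The function $\kappa=-|\partial|^{2s}\beta$ is positive wherever $\beta=0$, so $\overline{\alpha\kappa}>0$. Let $\Xi_1(y)=\int_y^\infty\chi$ and $\Xi_2(y)=\|\chi\|_2^{-2}\int_y^\infty\chi^2$. The beam and its perturbation are
$$\begin{aligned}
U_j&=\beta(\xi_j)\,\widetilde U_j,\qquad\widetilde U_j=A_j\chi_j\chi_{j+1}\zeta_j\,\alpha(\xi_{j+1}),\\
H_j&=\eta_jA_j\chi_j\chi_{j+1}^2\zeta_j\,\Xi_2(y_{j+2})\,\kappa(\xi_j)\,\big(e^{-\Theta_j|\partial|^{2s}}(\alpha\kappa)\big)(\xi_{j+1}),
\end{aligned}$$
where $\Theta_j=c_3\chi_j\alpha(\xi_j)\Xi_1(y_{j-1})$. The constants are
$$c_1=2^{\gamma+2s}c_*\int_{\mathbb R^2}\chi(|z|)dz,\qquad c_2=\frac2{c_1\|\chi\|_2^4\,\overline{\alpha\kappa}},\qquad A_j=\frac{c_2\Lambda^{1+\delta}h_{j-1}^{2s}}{D_{j+1}\ell_{j+1}w_j^2}, \tag{4.4}$$
$$c_3=\tfrac12c_1\|\chi\|_1\overline\beta\,A_{j-1}\ell_{j-1}w_{j-1}^2D_{j-1}(\Lambda/h_{j+1})^{2s}.$$
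Note that $c_3$ does not depend on $j$.

We keep the beams $J\le j\le n$ and take $\theta_0=t_n^{3K}$. At the ends of the chain we set $\Theta_J=0$ and $U_{J-1}=H_{n+1}=0$, and we replace $\Xi_2$ by $1$ in $H_n$. For $\lambda\in[0,1]$ let
$$V_j=U_j+\lambda H_j .$$

The identity $D_jy_j+D_{j+2}y_{j+2}=2(t_{j+1}-t)$ has two consequences on the support of $\chi_j\chi_{j+1}$. The factor $\Xi_2(y_{j+2})$ passes from $0$ to $1$ during $I_{j+1}$. The factor $\Xi_1(y_{j-1})$ passes from $0$ to $\|\chi\|_1$ during $I_j$. In particular $H_j(0)=0$ for $j<n$, and $\lambda H_n(0)$ is the seed. Since $\beta+c\kappa\ge0$ for small $c\ge0$, all $V_j(0)$ are nonnegative.

For $t\le2t_{j-1}$, the functions $g=U_j,\widetilde U_j,H_j/\eta_j$ satisfy
$$|g|+h_j^2|\nabla_v^2g|\lesssim A_j, \tag{4.5}$$
and are supported in
$$\mathcal B_j(t)=\{|x_1|\le Ct_j\ell_j,\ |x_\perp-X_j|\le\sqrt2D_j,\ |v_1|\le2\ell_j,\ |v_\perp-u_j|\le w_j\}\subset\mathcal S_j(t).$$
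We apply Lemma 3.3 to them with $\Omega_j=\{|v_1|\le3\ell_j,\ |v_\perp-u_j|\le2w_j\}$. Note that
$$A_j|\Omega_j|\approx h_j^{2s}/D_j,\qquad A_j|\mathcal B_j|\approx M_j:=h_{j-1}^{2s}D_j\ell_jt_j. \tag{4.6}$$

**Lemma 4.1.** *(1) For $t\in I_{j+1}$, the $x$-support of $U_{j+1}$ is disjoint from those of $\widetilde U_j$, $U_j$ and $H_j$.*

*(2) The functions $\mathcal TU_j$, $\mathcal T\widetilde U_j$ and $\mathcal TH_j-\mathcal L_{H_{j+1}}U_j-\mathcal L_{U_{j-1}}H_j$ are $O(\eta_j^2M_j)$ in $L^1([0,2t_j]\times\mathbb R^6)$.*

*Proof.* 1. During $I_{j+1}$ we have $\Theta_j=0$ on the support of $H_j$. So the last three functions in (1) contain the factor $\alpha(\xi_{j+1})$, while $U_{j+1}$ contains $\beta(\xi_{j+1})$. The remark after (4.3) gives (1).

2. On $\operatorname{supp}\zeta_j$, up to errors $O(w_j/D_j)$,
$$\mathcal Ty_j=\mathcal Ty_{j+1}=0,\qquad\mathcal Ty_{j+2}=-2/D_{j+2},\qquad\mathcal Ty_{j-1}=-2/D_{j-1}.$$
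The errors contribute $O(M_jw_jt_j/D_j)=O(\eta_j^2M_j)$. Modulo them, $\mathcal TU_j=\mathcal T\widetilde U_j=0$ and
$$\mathcal TH_j=\frac{2\eta_j\chi_{j+1}\chi^2(y_{j+2})\kappa(\xi_{j+1})}{\|\chi\|_2^2D_{j+2}}\,\kappa(\xi_j)\widetilde U_j-\frac{2c_3\chi_j\chi(y_{j-1})\alpha(\xi_j)}{D_{j-1}}\,|\partial_{\xi_{j+1}}|^{2s}H_j. \tag{4.7}$$
Here $|\partial_{\xi_{j+1}}|^{2s}$ acts only on the periodic factor. The first term lives in $I_{j+1}$ and is absent for $j=n$. The second lives in $I_j$ and is absent for $j=J$.

3. For $t\in I_{j+1}$, compute $\int H_{j+1}dv$ by freezing $\xi_{j+1}$ and changing variables from $v_1$ to $\xi_{j+2}$. For periodic $g$ we have
$$\int\chi^2(\varepsilon\xi)g(\xi)d\xi=\varepsilon^{-1}\|\chi\|_2^2\,\overline g+O(\|g\|_\infty),$$
and the semigroup preserves means. By (4.3) and (4.4),
$$2^{\gamma+2s}c_*h_j^{-2s}\int H_{j+1}dv=\frac{2\eta_j}{\|\chi\|_2^2D_{j+2}}\big(\chi_{j+1}\chi^2(y_{j+2})\kappa(\xi_{j+1})+O(\varepsilon_j)\big).$$
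For $t\in I_j$, the change of variables from $v_1$ to $\xi_{j-1}$ gives in the same way
$$2^{\gamma+2s}c_*(\Lambda/h_{j+1})^{2s}\int U_{j-1}dv=\frac{2c_3}{D_{j-1}}\big(\chi_j\chi(y_{j-1})\alpha(\xi_j)+O(\varepsilon_j)\big).$$
The right sides may be evaluated at any $v\in\Omega_j$.

Apply (3.5) to $\mathcal L_{H_{j+1}}U_j$ with fast variable $\xi_j$, and to $\mathcal L_{U_{j-1}}H_j$ with fast variable $\xi_{j+1}$. Its hypotheses follow from (4.2) and (4.3). We obtain the two terms of (4.7), with total error $O(\varepsilon_j^{s/2}\eta_jM_j)=O(\eta_j^2M_j)$. ∎

### 4.3. Uniform bounds

Take $\psi_0$ from Lemma 6.3, supported in the unit ball and equal to $1$ near the origin. The background is
$$R(t,x,v)=\rho_0(x-tv)\mu(v),\qquad\rho_0=1-\psi_0+\psi_0|x|^N .$$
For $N=0$ it is simply $\mu$. We solve the system
$$\mathcal TF_\bullet=Q(F,F_\bullet),\qquad F=F_{\rm b}+\sum_{j=J}^nF_j,\qquad F_{\rm b}(0)=R(0),\quad F_j(0)=V_j(0), \tag{4.8}$$
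where $\bullet\in\{{\rm b},J,\dots,n\}$. The sum $F$ then solves the truncated Boltzmann equation.

Let $\vartheta=\frac38-t^{1/4}$ and $\varrho^2=t^2\langle v\rangle^2+|x-tv|^2\approx t^2\langle v\rangle^2+|x|^2$. The first barrier is
$$Z=t^{1/4}W,\qquad W=\varrho^N\langle x\rangle^{-N-4}\langle v\rangle^{-N-12}e^{-\vartheta\langle v\rangle^2}.$$

For the second barrier put $\hat t_j=t_j^{1-\delta_1}$ and $\hat\tau_j=t+\hat t_j$, so that $\hat t_j^{\,K}=\ell_j$. The number $a_0=\mathfrak a[\,|u_j-\cdot|^N\mu\,](u_j)>0$ does not depend on $j$. We claim that, on $\mathcal S_j(t)$,
$$\|R\|_*\lesssim\tau_j^N,\qquad\mathfrak a[R]=a_0\hat\tau_j^N\big(1+O(\hat t_j/\hat\tau_j)+o(1)\big). \tag{4.9}$$
Indeed, $\rho_0(x)=|x|^N+O(|x|^{N+1})$. The function $\mathfrak a[\,|x-t\cdot|^N\mu\,](v)$ is a homogeneous polynomial of degree $N$ in $(t,x)$ with coefficients smooth in $v$. Finally, $(t,x)=\hat\tau_j(1,u_j)+O(\hat t_j)+o(\tau_j)$ on $\mathcal S_j(t)$.

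Define $c_4$ by $c_4^{2s}=a_0/(2s(K+1))$, let $L_j=c_4\hat\tau_j^K$, and set
$$E_j=\Gamma_j(t)A_j\Big(\frac{\hat t_j}{\hat\tau_j}\Big)^{K+\frac12}\phi\Big(\frac{v_1-x_1/\hat\tau_j}{L_j}\Big)\,\chi^q\Big(\frac{|v-u_j|}{4w(\tau_j)}\Big)\,\chi\Big(\frac{|x-X_j(t)|}{4D(\tau_j)}\Big),$$
$$\Gamma_j(0)=C_1,\qquad\Gamma_j'/\Gamma_j=C_2\,\hat t_j/\hat\tau_j^2+D_j^{-1}\mathbf 1_{I_j\cup I_{j+1}}.$$
We choose $C_1$ so that $V_j(0)\le E_j(0)$. The constant $C_2$ is fixed below from (4.9) alone, and $\Gamma_j\approx1$. Since $\tau_j^K\lesssim L_j\lesssim\ell(\tau_j)$, Lemma 3.2 applies to $E_j$ if $q$ is a large fixed integer.

We record the size of these barriers. Since $A_j\ell_j\approx t_j^{N-\delta_2}$ and $\hat t_j/\hat\tau_j\le\min\{1,\hat t_j/\tau_j\}$,
$$L_j\sup_{x,v}E_j\lesssim t_j^{N-\delta_2}(\hat t_j/\tau_j)^{2\delta_2}\le(t_j/\tau_j)^{\delta_2/2}\,\tau_j^{N-\delta_2(1+2\delta_1)}. \tag{4.10}$$
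At a given $(t,x)$ only indices with $\tau_j\approx t+|x|$ contribute. Summing a geometric series, we get
$$\|R\|_*+\|Z\|_*+\sum_j\|E_j\|_*\lesssim1+(t+|x|)^{N-2\delta_2}\mathbf 1_{|x|\le1}\lesssim t^{-1/8}. \tag{4.11}$$
On $\mathcal S_j(t)$ we also have
$$\nu[Z]+\sum_{k\ne j\pm1}\nu[E_k]=o(\tau_j^N),\qquad\nu[E_{j\pm1}]\lesssim h_j^{2s}D_j^{-1}\mathbf 1_{I_j\cup I_{j+1}}. \tag{4.12}$$
The second bound follows from (G) and (4.6). In the first, $\nu[Z]\lesssim t^{1/4}\tau_j^N$. By (G), only $k\equiv j\pmod4$ contribute to the sum, and these have relative velocities $O(w)$. With all scales evaluated at $\tau_j$, (4.10) and (4.2) bound the sum by
$$C\tau_j^N(\eta\varepsilon w)^{-2-4\delta_1}w^{2+\gamma+2s}\le C\tau_j^N\varepsilon^{-6}w^{(\gamma+2s)/2}\le C\tau_j^N\varepsilon^2 .$$

**Theorem 4.2.** *If $T$ is small, then for all $n>J$ and $\lambda\in[0,1]$ the system (4.8) has a nonnegative solution on $[0,T]$ with*
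$$|F_{\rm b}-R|\le Z,\qquad F_j\le E_j+t_j^{\delta_2/2}Z. \tag{4.13}$$

*Proof.* Let $(G_\bullet)$ be a nonnegative family satisfying (4.13), with sum $G$. We show that the solutions of $\mathcal TF_\bullet=Q(G,F_\bullet)$ with the data of (4.8) satisfy (4.13) too.

1. We have $\mathcal T\varrho\ge0$ and $-\vartheta'=\frac14t^{-3/4}$. Lemma 3.1 with $P=\varrho^N\langle v\rangle^{-N-12}$, together with (4.11), gives
$$\mathcal TZ-Q(G,Z)\ge\big(\tfrac14t^{-3/4}-Ct^{-1/8}\big)\langle v\rangle^2Z\ge\tfrac18t^{-1/2}\langle v\rangle^2W. \tag{4.14}$$
The same lemma gives $|Q(G,R)|\lesssim t^{-1/8}\langle v\rangle^2W$. This is immediate for $|x|\le2$. For $|x|>2$ write
$$Q(G,R)=Q(G-\mu,\mu)+Q(G,R-\mu),$$
and use that $\|G-\mu\|_*\lesssim\langle x\rangle^{-4}$, while $\langle x\rangle\lesssim\langle v\rangle$ on the support of $R-\mu$. Since $\mathcal TR=0$, Lemma 6.1 yields $|F_{\rm b}-R|\le Z$.

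2. The last two factors of $E_j$ are nondecreasing along characteristics in $\mathcal S_j$, because $D'\ge\varepsilon^2\ge2w$. The argument $y$ of $\phi$ satisfies $\mathcal Ty=-(K+1)y/\hat\tau_j$. By (6.5),
$$\mathcal TE_j\ge\Big(\frac{\Gamma_j'}{\Gamma_j}+\frac1{2\hat\tau_j}-\frac{2s(K+1)}{\hat\tau_j}\frac{|\partial|^{2s}\phi}\phi\Big)E_j .$$
Apply (3.3) and (4.9) to $Q(R,E_j)$. Apply (3.2), (4.11) and (4.12) to $Q(G-R,E_j)$. Since $a_0\hat\tau_j^NL_j^{-2s}=2s(K+1)/\hat\tau_j$ and $L_j\gtrsim\ell_j$, we obtain
$$\begin{aligned}
Q(G,E_j)\le{}&\Big(-\frac{2s(K+1)}{\hat\tau_j}\frac{|\partial|^{2s}\phi}\phi+C'\frac{\hat t_j}{\hat\tau_j^2}+\frac{o(1)}{\hat\tau_j}+C\frac{\varepsilon_j^{2s}}{D_j}\mathbf 1_{I_j\cup I_{j+1}}\Big)E_j\\
&+Ct_j^{\delta_2/2}\tau_j^{-11\delta_2}W .
\end{aligned}$$
The last term bounds the remainder $\mathcal R$, by (4.10), (4.11) and $w^{-12}\le\tau_j^{-6\delta_2}$. The constant $C'$ comes only from (4.9), and we take $C_2=C'$. For small $T$ it follows that
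$$\mathcal TE_j-Q(G,E_j)\ge-Ct_j^{\delta_2/2}t^{-1/8}W .$$
By (4.14), $E_j+t_j^{\delta_2/2}Z$ is a supersolution, and Lemma 6.1 gives (4.13).

3. Iterate the map $G\mapsto F$, starting from $(R,0,\dots,0)$. For fixed $n$ the iterates are uniformly bounded, and $Q$ is a bounded bilinear map on $L^\infty$. The iteration therefore converges in $L^\infty$, by Gronwall's inequality. ∎

## 5. Non-uniqueness for hard potential

### 5.1. Estimate on the error

The perturbation $H_j$ has relative size $\eta_j$. We show that the error has relative size $\eta_j^2$.

**Theorem 5.1.** *If $T$ is small, the solutions of Theorem 4.2 satisfy*
$$e_j:=M_j^{-1}\sup_{t\le2t_j}\|F_j(t)-V_j(t)\|_{L^1_{x,v}}\lesssim\eta_j^2,\qquad J\le j\le n .$$

*Proof.* By Lemma 6.1, $M_je_j$ is at most the norm of $Q(F,V_j)-\mathcal TV_j$ in $L^1([0,2t_j]\times\mathbb R^6)$. In this proof $\|\cdot\|$ denotes that norm. Write
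$$F=F^++F^-+F^\circ,\qquad F^\pm=F_{j\pm1}\mathbf 1_{\mathcal S_{j\pm1}},$$
with the convention $F_{n+1}=F_{J-1}=0$ and $e_{n+1}=e_{J-1}=0$.

1. Let $g$ be one of the functions in (4.5). By (4.9), (4.12) and (4.13), we have $\nu[F^\circ]\lesssim t_j^N=\eta_j^2h_j^{2s}/t_j$ on $\mathcal S_j(t)$. Hence (3.4), (4.6) and (4.11) give
$$\|\mathcal L_{F^\circ}g\|+\|(S*F)g\|\lesssim(\eta_j^2+t_j^{7/8})M_j\lesssim\eta_j^2M_j. \tag{5.1}$$
If $G$ is supported in $\mathcal S_{j+1}$ or $\mathcal S_{j-1}$, it meets $g$ only during the corresponding interval $I=I_{j+1}$ or $I_j$. So (3.4) and (4.6) give
$$\|\mathcal L_Gg\|\lesssim\sup_{t\in I}\|G(t)\|_{L^1_{x,v}}. \tag{5.2}$$

2. We claim that, for $j<n$,
$$\sup_{t\le2t_{j+1}}\|(F_j-\widetilde U_j)_+\|_{L^1_{x,v}}\lesssim\eta_j^2M_j. \tag{5.3}$$
The positive part vanishes initially, and $F^-$ does not act before $2t_{j+1}$. By Lemmas 6.1 and 4.1 and by (5.1), it remains to bound $\mathcal L_{F^+}\widetilde U_j$. During $I_{j+1}$ we have $|\nabla_v^2\widetilde U_j|\lesssim A_j\ell_j^{-2}$, by (4.3). Using (3.4) with $h=\ell_j$, and (4.12), we get $\|\mathcal L_{F^+}\widetilde U_j\|\lesssim\varepsilon_j^{2s}M_j\le\eta_j^2M_j$.

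3. For $t\in I_{j+1}$ write $F^+=U_{j+1}+\lambda H_{j+1}+\Delta$, where $\|\Delta(t)\|_{L^1}\le M_{j+1}e_{j+1}$. By Lemma 4.1(1), $\mathcal L_{U_{j+1}}V_j=0$. By (5.2),
$$\|\mathcal L_{F^+}V_j-\lambda\mathcal L_{H_{j+1}}U_j\|\le\|\mathcal L_\Delta U_j\|+C\eta_j(\eta_j+e_{j+1})M_j .$$
For the first term on the right we need a constant independent of $\Lambda$. For small $T$, (4.3) shows that during $I_{j+1}$ the constant in (4.5) for $U_j$ depends only on $\chi,\alpha,\beta$. Moreover $|I_{j+1}|=32D_j$, $|\Omega_j|=24\pi\ell_jw_j^2$, and $\nu[\Delta]\le9\|\Delta\|_{L^1_v}$ on $\Omega_j$. By (4.4) and (4.6),
$$D_jA_j\ell_jw_j^2h_j^{-2s}M_{j+1}=c_2\Lambda^\delta M_j .$$
Therefore (3.4) gives
$$\|\mathcal L_\Delta U_j\|\le C_0\Lambda^\delta e_{j+1}M_j, \tag{5.4}$$
where $C_0$ depends only on $B,\chi,\alpha,\beta$.

4. For $t\in I_j$, Lemma 4.1(1) shows that $F^-\le(F_{j-1}-\widetilde U_{j-1})_+$ on the $x$-support of $U_j$. So $\|\mathcal L_{F^-}U_j\|\lesssim\eta_j^2M_j$, by (5.2) and (5.3). Another application of (5.2) gives
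$$\|\mathcal L_{F^-}H_j-\mathcal L_{U_{j-1}}H_j\|\lesssim\eta_j(\eta_j+e_{j-1})M_j .$$

5. Combining steps 1, 3 and 4 with Lemma 4.1(2), we find
$$e_j\le C_0\Lambda^\delta e_{j+1}+C\eta_j(e_{j-1}+e_{j+1})+C\eta_j^2 .$$
Let $e=\max_je_j/\eta_j^2<\infty$. Since $\eta_{j+1}^2=\Lambda^{-2\delta}\eta_j^2$, we get $e\le(C_0\Lambda^{-\delta}+o(1))e+C$. As $C_0\Lambda^{-\delta}\le\frac12$, the theorem follows. ∎

### 5.2. Proof of Theorem 1.2

1. *The datum.* Let
$$F_0=R(0)+\sum_{j\ge J}U_j(0).$$
It does not depend on $\lambda$, and the sum is locally finite for $x\ne0$. We have $A_j\lesssim t_j^{N-K-O(\delta)}$ and $|\mathcal B_j|\lesssim t_j^{3+2K-O(\delta)}$. Each derivative of $V_j(0)$ costs at most $Ct_j^{-1-K}$. By interpolation,
$$\|V_j(0)\|_{H^m}\lesssim t_j^{N+\frac32-m(K+1)-O(\delta)},\qquad\|V_j(0)\|_{L^p}\lesssim A_j|\mathcal B_j|^{1/p}\lesssim t_j^{N-K+\frac{3+2K}p-O(\delta)}. \tag{5.5}$$
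For small $\delta$ both exponents are positive, provided that
$$m<\frac{(2N+3)s}{N+1+2s},\qquad p\big(1+N(1-2s)\big)<2N+2+6s .$$
In case (A) these hold with $N=0$. In case (B) they hold with $N\ge2$ large.

We choose the parameters in the order $N,\delta,\Lambda,\psi_0,T,J$. Taking $\psi_0$ small in $H^{3/2}$ and $J$ large makes $f_0$ as small as required. The data of the solutions $F^n$ of (4.8) are smooth, and their perturbations converge to $f_0$ in $H^m\cap L^p$.

2. *The limit.* Fix $\lambda$. By (4.13),
$$F^n\le\overline F:=R+CZ+\sum_{j\ge J}E_j .$$
By (4.10),
$$\sum_{j\ge J}E_j\lesssim t_J^{\delta_2/2}t^{-K-1}\mathbf 1_{|x|\le1,\,|v|\le2}. \tag{5.6}$$
By (4.11), $\iint\overline F\,\overline F_*(|v-v_*|^{\gamma+1}+|v-v_*|^{\gamma+2})\,dvdv_*\lesssim t^{-1/4}$. So $F^n$ is equicontinuous in time with values in distributions. Along a subsequence, $F^n(t)\rightharpoonup F^\lambda(t)$ in $L^1_{\rm loc}$ for every $t$.

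For $t$ bounded away from $0$, (5.6) allows us to apply Lemma 6.2. Along a further subsequence, $F^n(t,x,\cdot)\rightharpoonup F^\lambda(t,x,\cdot)$ for almost every $(t,x)$. Hence $F^nF^n_*\rightharpoonup F^\lambda F^\lambda_*$, with majorant $\overline F\,\overline F_*$. The truncated versions of $\mathcal A\varphi$ converge pointwise and satisfy the same bound as $\mathcal A\varphi$. Thus $F^\lambda$ satisfies (1.3) with the full kernel.

3. *Properties.* Statement (3) and the pointwise bound in (2) follow from (4.11), (4.13) and (5.6). The local conservation laws pass to the limit by domination. The bounded solutions $F^n$ satisfy the $H$-theorem. The entropy inequality follows, because $\mathscr H$ is convex in $F$ and continuous in $f\in L^2$, and $\mathscr D$ is convex in $(FF_*,F'F'_*)$.

Each $F_j$ conserves its mass, which is $O(M_j)$. The function $\min\{F_j,E_j\}$ is $O(A_j)$ and has bounded velocities. So its $L^2$ and $L^p$ norms decay geometrically in $j$, as in (5.5). The rest of $F_j$ is at most $t_j^{\delta_2/2}Z$. This gives the bounds and the weak continuity in (1).

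For fixed $j<n$, Lemmas 3.1 and 6.1 give $\|F_j(t)-U_j(t)\|_{L^1}\le C_jt^{7/8}$, uniformly in $n$. Together with (4.13) and the geometric decay just proved, this gives strong continuity at $t=0$.

4. *The solutions are distinct.* Let $t=t_j/2$ and $J<j<n$. By (G), no $E_k$ with $k\ne j$ meets $\mathcal B_j(t)$. Hence on $\mathcal B_j(t)$,
$$|F^n-R-F_j|\lesssim t_j^N\lesssim\eta_j^2A_j .$$
Theorem 5.1 and weak lower semicontinuity give
$$\|(F^\lambda-R-U_j-\lambda H_j)(t)\|_{L^1(\mathcal B_j(t))}\lesssim\eta_j^2M_j .$$
At this time $\Xi_2=1$ and $\Theta_j=0$ on the support of $H_j$, so $\|H_j(t)\|_{L^1}\gtrsim\eta_jM_j$. Therefore
$$\|(F^\lambda-F^{\lambda'})(t_j/2)\|_{L^1(\mathcal B_j)}\ge\big(c|\lambda-\lambda'|-C\eta_j\big)\eta_jM_j .$$
If $\lambda\ne\lambda'$, this is positive for all large $j$. Since $t_j\to0$, the proof is complete. ∎

### 5.3. Proof of Corollary 1.3

For $N=0$ we have $R=\mu$, and the beams stay in a small ball. The proof therefore applies on $\mathbb T^3$, with the factor $\langle x\rangle^{-4}$ removed from $W$. By (4.13) and (5.6),
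$$|F^\lambda(T)-\mu|\lesssim\big(T^{1/4}+t_J^{\delta_2/2}T^{-K-1}\big)e^{-|v|^2/4}.$$
Choose $T$ small and then $J$ large. Theorem 6.4 continues each $F^\lambda$ from time $T$. ∎

## 6. Appendix

### 6.1. Carleman representation and cancellation lemma

We refer to [2, 21]. Put $u=v'_*$, $z=v'-v$ and $r=|v-u|$. Then $z\perp v-u$, $v_*=u+z$ and $\tan(\theta/2)=|z|/r$. For the truncated kernel,
$$Q(G,g)=\mathcal L_Gg+(S*G)g,\qquad\mathcal L_Gg(v)=\int G(u)\int_{z\perp v-u}\big(g(v+z)-g(v)\big)\mathsf k(r,|z|)\,dz\,du,$$
where $\mathsf k$ is the truncated kernel times $4/(r|v-v_*|)$. Uniformly in $\theta_0$,
$$|S(v)|\lesssim|v|^\gamma,\qquad0\le\mathsf k\lesssim r^{\gamma+2s}|z|^{-2-2s}\mathbf 1_{|z|\le r}. \tag{6.1}$$
If $\theta_0r\le|z|\le r\le1/(4\theta_0)$, then (1.2) gives
$$\mathsf k=2^{-2s}b_0r^{\gamma+2s}|z|^{-2-2s}\big(1+O((|z|/r)^{\delta_0})\big). \tag{6.2}$$
Since $|v'-v_*|\le|v-v_*|\le\sqrt2|v'-v_*|$ on the support of $\mathsf k$,
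$$\langle v\rangle/\langle v'\rangle+\langle v'\rangle/\langle v\rangle\lesssim\langle v_*\rangle. \tag{6.3}$$

Let $\mathbf e$ be a unit vector. By homogeneity, the image of the measure $|z|^{-2-2s}dz$ on the plane $z\perp\mathbf e$ under $z\mapsto z_1$ is a constant times $|\mathbf e_\perp|^{2s}|y|^{-1-2s}dy$. In particular,
$$2^{-2s}b_0\ {\rm p.v.}\!\int_{z\perp\mathbf e}\frac{g(y+z_1)-g(y)}{|z|^{2+2s}}dz=-c_*|\mathbf e_\perp|^{2s}|\partial|^{2s}g(y). \tag{6.4}$$

### 6.2. The linear equation

**Lemma 6.1.** *Let the kernel be truncated and let $G\ge0$ be bounded. Then $\mathcal Tg=Q(G,g)$ has a unique bounded solution for each bounded datum, and bounded sub- and supersolutions obey the comparison principle. If $\mathcal Tg=Q(G,g)+\Sigma$ with $g(0)$ and $\Sigma$ integrable, then*
$$\|g_\pm(t)\|_{L^1}\le\|g_\pm(0)\|_{L^1}+\int_0^t\|\Sigma_\pm\|_{L^1}dt'.$$

*Proof.* The gain operator is positive and bounded on $L^1$ and $L^\infty$, and the collision frequency is bounded. The Duhamel series therefore defines a positive evolution. It preserves mass because $\int Q(G,g)dv=0$. ∎

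### 6.3. The stable density

Let $\phi$ be the probability density on $\mathbb R$ with characteristic function $e^{-|\xi|^{2s}}$. It is smooth, $\phi\approx\langle y\rangle^{-1-2s}$, and $|\phi^{(i)}|\lesssim\langle y\rangle^{-1-2s-i}$. See [5] for the asymptotics; the derivative bounds follow by integration by parts in the Fourier integral. Self-similarity of the fractional heat kernel gives
$$\phi+y\phi'=2s|\partial|^{2s}\phi. \tag{6.5}$$
The pointwise bounds imply
$$\int\frac{|\phi(y+y')+\phi(y-y')-2\phi(y)|}{|y'|^{1+2s}}dy'+\int_{|y'|>1}\frac{\phi(y+y')}{|y'|^{1+2s}}dy'\lesssim\phi(y). \tag{6.6}$$

### 6.4. Further tools

**Lemma 6.2** (velocity averaging, [13]). *Suppose that, locally in $(t,x,v)$, $g_n$ is bounded in $L^2$ and $\mathcal Tg_n$ is bounded in $L^2_{t,x}H^{-k}_v$ for some $k$. Then $\int g_n\psi\,dv$ is relatively compact in $L^2_{\rm loc}$ for every $\psi\in C_c^\infty(\mathbb R^3)$.*

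**Lemma 6.3.** *Every ball of $\mathbb R^3$ supports smooth functions $0\le\psi\le1$, equal to $1$ near its centre, with arbitrarily small $H^{3/2}$ norm.*

*Proof.* For a ball centred at $0$, take $\psi=k^{-1}\sum_{i=k}^{2k-1}\chi(2^i|x|)$. The $\dot H^{3/2}$ product of the terms $i$ and $i'$ is $O(2^{-3|i-i'|})$. Hence $\|\psi\|^2_{H^{3/2}}\lesssim1/k$. ∎

The last statement is a special case of the main theorems of [22]. The normalization of mass, momentum and energy used there only multiplies the kernel by a constant close to $1$.

**Theorem 6.4** ([22]). *Let $0\le\gamma+2s\le2$. There is $\varepsilon_1>0$ such that every measurable $F_1\ge0$ on $\mathbb T^3\times\mathbb R^3$ with $|F_1-\mu|\le\varepsilon_1e^{-|v|^2/4}$ is the datum of a global solution of (1.1) which is smooth for $t>0$.*
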